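\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bS}{\mathbf S}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\ex}{\mathbf e}
\newcommand{\ind}[1]{1_{#1}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Variation of multi-parameter polynomial averages]{Variational estimates for multi-parameter polynomial ergodic averages over the integers and the primes}
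\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $r$-variational inequalities on $L^p$, for all $r>2$ and $p\in(1,\infty)$, for multi-parameter polynomial ergodic averages of commuting transformations. The variation is taken over all increasing chains of rectangles, chosen separately at each point. The polynomials are arbitrary, and each variable may run over either the integers or the primes. We also obtain oscillation inequalities with no lacunarity assumption. The main new tool is a L\'epingle inequality for multi-parameter martingales, which is combined with a circle method that proceeds by induction on the number of parameters.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A brief history}
Write $[M]:=(0,M]\cap\ZZ$, and let $\EE$ denote the average over a finite set. Answering a question of Bellow and Furstenberg, Bourgain \cite{B} showed that the polynomial averages $\EE_{m\in[M]}f(T^{P(m)}x)$ converge almost everywhere when $f\in L^p$ and $1<p<\infty$. With one parameter this theorem now has a precise quantitative form. The $r$-variation of the averages is bounded on $L^p$ for every $r>2$ \cite{MST}, exactly as in L\'epingle's inequality for martingales \cite{L}. Trojan \cite{T} proved the same for prime variables, where convergence goes back to Bourgain, Wierdl \cite{W} and Nair \cite{N}.

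The theory with several independent parameters began with Dunford \cite{D} and Zygmund \cite{Z}. Bourgain, Mirek, Stein and Wright \cite{BMSW} proved convergence, a maximal inequality and an oscillation inequality for
\[
\EE_{m\in[M_1]\times\dots\times[M_k]}f(T^{P(m)}x),\qquad P\in\ZZ[\mathrm m_1,\dots,\mathrm m_k].
\]
Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{H} recently extended all three conclusions to any number of commuting transformations and polynomials. Both papers concern integer variables. Their oscillation inequalities restrict the side lengths to a lacunary set and refer to a sequence of rectangles that is fixed in advance. For prime variables, Mehlhop \cite{Me} treated compositions of one-parameter averages, which leaves out even the orbit $T^{m_1m_2}x$.

Whether the $r$-variation has a useful multi-parameter counterpart was left open in \cite[Section 6.3]{BMSW}. Linear averages over nested rectangles were studied by Jones, Rosenblatt and Wierdl \cite{JRW}, but we know of no variational estimate in which the nested sequence may be chosen freely at each point. We prove such an estimate here.

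\subsection{Statement of the main results}
For $s,t\in\RR^k$ write $s\preceq t$ if $s_i\le t_i$ for all $i$. A \emph{chain} is a finite sequence $t_0\preceq\dots\preceq t_J$. For complex numbers $(\mathfrak a_t:t\in Y)$ indexed by $Y\subseteq\RR^k$, and a chain $I=(I_0,\dots,I_J)$ in $\RR^k$, put
\begin{align*}
V^r(\mathfrak a_t:t\in Y)&:=\sup_{\text{chains }(t_j)\subseteq Y}\Big(\sum_j|\mathfrak a_{t_{j+1}}-\mathfrak a_{t_j}|^r\Big)^{1/r},\\
O_I(\mathfrak a_t:t\in Y)&:=\Big(\sum_{j=0}^{J-1}\ \sup_{s,t\in Y:\ I_j\preceq s\preceq t\preceq I_{j+1}}|\mathfrak a_t-\mathfrak a_s|^2\Big)^{1/2}.
\end{align*}
An empty supremum is zero. When $I\subseteq Y$, the second quantity dominates the oscillation used in \cite{BMSW,H}.

Let $T_1,\dots,T_d$ be commuting invertible measure-preserving transformations of a $\sigma$-finite space $X$. Let $P_1,\dots,P_d\in\ZZ[\mathrm m_1,\dots,\mathrm m_k]$ have degree at most $D\ge1$ in each variable. Let each of $\bA_1,\dots,\bA_k$ be either $\ZZ_+$ or the set $\PP$ of primes. For $M\in\mathbb M:=\prod_i[\min\bA_i,\infty)$ define
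\[
A_Mf(x):=\EE_{m\in\prod_{i}(\bA_i\cap[M_i])}\,f\big(T_1^{P_1(m)}\cdots T_d^{P_d(m)}x\big).
\]

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty)$ and $f\in L^p(X)$.
\begin{itemize}
\item[(i)] (Mean and pointwise ergodic theorem) The averages $A_Mf$ converge in $L^p(X)$ and almost everywhere as $\min_iM_i\to\infty$.
\item[(ii)] (Maximal ergodic theorem) One has $\|\sup_{M\in\mathbb M}|A_Mf|\|_{L^p(X)}\lesssim_{k,D,p}\|f\|_{L^p(X)}$.
\item[(iii)] (Oscillation ergodic theorem) Uniformly over all chains $I$,
\[
\|O_I(A_Mf:M\in\mathbb M)\|_{L^p(X)}\lesssim_{k,D,p}\|f\|_{L^p(X)}.
\]
\item[(iv)] (Variational ergodic theorem) For every $r>2$,
\[
\|V^r(A_Mf:M\in\mathbb M)\|_{L^p(X)}\lesssim_{k,D,p,r}\|f\|_{L^p(X)}.
\]
\end{itemize}
\end{theorem}

A few comments will place the theorem in context.
\begin{enumerate}
\item[1.] For integer variables, (i), (ii) and the lacunary case of (iii) are due to \cite{BMSW} when $d=1$ and to \cite{H} in general. We do not use those results. The additions, for $k\ge2$, are part (iv), the full range of $M$ in (iii), and all four parts for prime variables. For $d=1$ and integer variables, the full range in (iii) is mentioned without proof in \cite{BMSW}.
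\item[2.] The ranges of exponents are sharp. Part (iv) fails for $r=2$ already for Birkhoff averages, see \cite{JW}, and pointwise convergence fails for $p=1$ \cite{BM}.
\item[3.] Let $N_\lambda(x)$ be the largest number of jumps of size at least $\lambda$ made by $A_Mf(x)$ along any chain. Part (iv) gives $\|\sup_{\lambda>0}\lambda N_\lambda^{1/r}\|_{L^p}\lesssim\|f\|_{L^p}$ for $r>2$. We do not obtain the endpoint jump inequality, which would bound $\sup_\lambda\|\lambda N_\lambda^{1/2}\|_{L^p}$.
\end{enumerate}

\subsection{Overview of the paper}
Section \ref{sec:2} collects tools, and Section \ref{sec:3} reduces Theorem \ref{thm:main} to an estimate for multipliers. Section \ref{sec:4} contains the multi-parameter L\'epingle inequality. The stopping times of the classical proof are replaced there by a height function: the height of $z$ is the length of the longest chain of boxes below $z$ that carry large increments. This is Mirsky's device for partially ordered sets \cite{Mi}. It is useful here because the height is adapted to the filtration, so that its level sets split the martingale orthogonally.

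Section \ref{sec:5} treats exponential sums at a single scale. Section \ref{sec:6} shows that multipliers with a certain product structure have small variation as soon as they are uniformly small. Section \ref{sec:7} freezes the shortest variable and inducts on $k$. The error that arises either has this product structure or is a sum of almost orthogonal pieces.

\section{Notation and useful tools}\label{sec:2}

\subsection{Basic notation}
We write $\NN=\{0,1,\dots\}$, $\ex(x)=e^{2\pi ix}$, and $\|x\|=\dist(x,\ZZ)$. The operator with Fourier multiplier $\mathfrak a$, on a lattice or a Euclidean space, is $T[\mathfrak a]$. The multiplier $\ex(v\cdot\xi)$ corresponds to $f\mapsto f(\cdot-v)$. Fix a smooth $\eta$ with $\ind{[-1,1]}\le\eta\le\ind{[-2,2]}$ and put $\eta_t(\xi):=\eta(2^t\xi)$.

Let $\Gamma:=\{0,\dots,D\}^k\setminus\{0\}$ and $y^\Gamma:=(y^\gamma)_{\gamma\in\Gamma}$. We always write $M\in[1/2,\infty)^k$ as
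\[
M_i=2^{n_i}u_i,\qquad n\in\ZZ^k,\quad u\in[1,2)^k,\qquad\text{and put}\quad n_*:=\min_in_i.
\]
Set $w_u(y):=\prod_iw_{u_i}(y_i)$, where $w_{u_i}:=u_i^{-1}\ind{(0,u_i]}$. For $E\subseteq\Gamma$ let $\langle E\rangle$ be the set of $i$ such that $\gamma_i>0$ for some $\gamma\in E$. We shall use the following observation.
\begin{equation}\label{eq:fibre}
\text{Along a chain with $(\gamma\cdot n)_{\gamma\in E}$ constant, $n_i$ is constant and $u_i$ is nondecreasing for $i\in\langle E\rangle$.}
\end{equation}

Implied constants may depend on the dimensions, on $D,p,r$, and on auxiliary exponents $A,B$. Positive exponents called $c,c_p,C$ may change from line to line, but \emph{they never depend on $A$ or $B$}.

\subsection{Chain norms}
Variation and oscillation will be treated together. For finite $Y$, the symbol $\bS(\mathfrak a_t:t\in Y)$, or $\bS(\mathfrak a;Y)$, stands for one of the norms
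\[
\sup_Y|\mathfrak a|+V^r(\mathfrak a_t:t\in Y)\quad(r>2\text{ fixed}),\qquad\qquad\sup_Y|\mathfrak a|+O_I(\mathfrak a_t:t\in Y).
\]
In the second case all estimates are uniform in $I$. A set $Y'\subseteq Y$ is \emph{convex} if $s\preceq t\preceq s'$ with $s,s'\in Y'$ and $t\in Y$ implies $t\in Y'$.
\begin{itemize}
\item[(S1)] If $Y$ is partitioned into convex sets $Y_\alpha$, then $\bS(\mathfrak a;Y)\le4(\sum_\alpha\bS(\mathfrak a;Y_\alpha)^2)^{1/2}$.
\item[(S2)] $\bS(\mathfrak b\mathfrak a;Y)\le(\sup_Y|\mathfrak b|+V^1(\mathfrak b_t:t\in Y))\,\bS(\mathfrak a;Y)$.
\item[(S3)] If $\phi:Y\to\RR^d$ preserves or reverses order, then $\bS(\mathfrak a\circ\phi;Y)\le\bS(\mathfrak a;\phi(Y))$. Here $I$ is replaced by a chain that depends only on $I$ and $\phi$.
\end{itemize}
For (S1), a chain enters and leaves each $Y_\alpha$ at most once. Hence the increments between different cells have $\ell^2$ norm at most $2(\sum_\alpha\sup_{Y_\alpha}|\mathfrak a|^2)^{1/2}$. Property (S2) is the product rule. For (S3), extend $\phi$ monotonically to $\RR^k$ and use $\phi(I)$. Note that for fixed $y$ the factor $\mathfrak b_u=w_u(y)$ costs only $O(1)$ in (S2).

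For multipliers $(\mathfrak a_M:M\in Y)$ on $\TT^\Gamma$, with $Y$ arbitrary, let $\|\mathfrak a\|_{p,Y}$ be the least $K$ such that
\[
\|\bS(T[\mathfrak a_M]f:M\in Y')\|_{\ell^p}\le K\|f\|_{\ell^p}
\]
for all $f$, all finite $Y'\subseteq Y$, and all $I$. These norms interpolate in $p$, and $\|\mathfrak a_M\|_{L^\infty}\le\|\mathfrak a\|_{2,Y}$. By (S1), $\|\mathfrak a\|_{p,Y}\le4\sum_\alpha\|\mathfrak a\|_{p,Y_\alpha}$ for any partition into convex sets.

\subsection{Two multiplier theorems}
The sampling principle \cite[Corollary 2.1]{MSW} says the following. Let $\phi$ be supported in $q^{-1}[-1/2,1/2)^d$, where $q\in\ZZ_+$, with values in the operators between finite-dimensional Banach spaces $B_1$ and $B_2$. Then the multiplier $\sum_{b\in\ZZ^d}\phi(\xi-b/q)$ has $\ell^p(B_1)\to\ell^p(B_2)$ norm at most $C_d\|T[\phi]\|_{L^p(B_1)\to L^p(B_2)}$.

For an integer $H\ge10$ let $\cR_H\subset\RR$ be the set of rationals with denominator at most $H$. Put $\Theta_H[\phi](\xi):=\sum_{\theta\in\cR_H}\phi(\xi-\theta)$. Let $p_0$ be the least even integer with $p_0\ge\max(p,p')$. We use the Ionescu--Wainger theorem for canonical fractions \cite[Theorem 3.3]{KMPWW}, see also \cite{KMSZ}. If $\phi$ is supported in $[-H^{-2p_0},H^{-2p_0}]$, then
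\[
\|T[\Theta_H[\phi]]\|_{\ell^p(\ZZ)\to\ell^p(\ZZ)}\le\kappa_p(H)\|T[\phi]\|_{L^{p_0}(\RR)\to L^{p_0}(\RR)},
\]
where $\kappa_p(H)\lesssim_\varepsilon H^\varepsilon$ for every $\varepsilon>0$. By Plancherel's theorem we may take $\kappa_2=1$. Suppose that finitely many $\phi_j$ have such supports, and that all sums $\sum_j\pm\phi_j$ have $L^{p_0}$ multiplier norm at most $K$. The inequalities of Khintchine and Marcinkiewicz--Zygmund then give
\begin{equation}\label{eq:IW}
\big\|(T[\Theta_H[\phi_j]]f_\iota)_{\iota,j}\big\|_{\ell^p(\ell^2)}\lesssim\kappa_p(H)K\|(f_\iota)_\iota\|_{\ell^p(\ell^2)}.
\end{equation}
On $\ZZ^\Gamma$ this can be applied to one coordinate after another.

\section{Basic reductions: Proof of Theorem \ref{thm:main}}\label{sec:3}

Let $\lambda_i(m)=1$ if $\bA_i=\ZZ_+$, and $\lambda_i(m)=\log m$ if $\bA_i=\PP$. Put
\[
\vartheta_i(x):=\sum_{m\in\bA_i\cap[x]}\lambda_i(m),\qquad a_i(y):=\min\{m\in\bA_i:\vartheta_i(m)\ge y\}\quad(y>0).
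\]
Thus $a_i$ takes each value $m\in\bA_i$ on an interval of length $\lambda_i(m)$. With $\mathbf a(y):=(a_i(y_i))_{i\in[k]}$, define
\[
m_M(\xi):=\frac1{M_1\cdots M_k}\int_{\prod_i(0,M_i]}\ex\big(\xi\cdot\mathbf a(y)^\Gamma\big)\,dy,\qquad\xi\in\TT^\Gamma.
\]

\begin{theorem}\label{thm:Z}
For every $p\in(1,\infty)$ one has $\|m\|_{p,[1/2,\infty)^k}\lesssim1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $P_j(m)=P_j(0)+\sum_{\gamma\in\Gamma}c_{j,\gamma}m^\gamma$. The maps $\prod_jT_j^{c_{j,\gamma}}$, $\gamma\in\Gamma$, generate an action of $\ZZ^\Gamma$. Let $\tilde A_M$ be the average over $y\in\prod_i(0,M_i]$ obtained by substituting $m=\mathbf a(y)$ in the orbit. Theorem \ref{thm:Z} and Calder\'on's transference principle \cite{C} give $\|\bS(\tilde A_Mf:M\in Y)\|_{L^p}\lesssim\|f\|_{L^p}$ for all finite $Y\subset[1/2,\infty)^k$.

We remove the weights by summation by parts, as in \cite{MTZ}. Enumerate $\bA_i$ as $b_1<b_2<\dots$. For any function $F$,
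\[
\frac1N\sum_{j\le N}F(b_j)=\sum_{j\le N}\frac{\mu_N(j)}{\vartheta_i(b_j)}\int_0^{\vartheta_i(b_j)}F(a_i(y))\,dy,\qquad
\mu_N(j):=\frac{\vartheta_i(b_j)}N\Big(\frac1{\lambda_i(b_j)}-\frac{\ind{j<N}}{\lambda_i(b_{j+1})}\Big).
\]
Here $\mu_N$ is a probability measure on $[N]$, and $\mu_N([j])$ is nonincreasing in $N$ for each $j$. The quantiles of $\mu_N$ are therefore nondecreasing in $N$. Consequently
\[
A_Mf=\int_{(0,1)^k}\tilde A_{\phi_s(M)}f\,ds
\]
with order-preserving maps $\phi_s:\mathbb M\to[1/2,\infty)^k$. Parts (ii)--(iv) now follow from (S3), Minkowski's inequality and monotone convergence.

Suppose that $A_Mf(x)$ diverges as $\min_iM_i\to\infty$. Then there is $\varepsilon>0$ such that every $M$ admits $\tilde M\succeq M$ with $|A_{\tilde M}f(x)-A_Mf(x)|>\varepsilon$. This makes $V^r$ infinite at $x$. So (iv) gives convergence almost everywhere, and (ii) then gives convergence in norm.
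\end{proof}

We record how to separate the first variable. Primed objects refer to the variables $2,\dots,k$, and we write $\gamma=(j,\beta)$ with $j=\gamma_1$. For $a\in\ZZ$ put
\[
\tau_a^0\xi:=\sum_{j=1}^D\xi_{j,0}a^j,\qquad\tau_a\xi:=\Big(\sum_{j=0}^D\xi_{j,\beta}a^j\Big)_{\beta\in\Gamma'}.
\]
Then
\begin{equation}\label{eq:freeze}
m_M(\xi)=\int w_{u_1}(y_1)\,\ex(\tau_a^0\xi)\,m'_{M'}(\tau_a\xi)\,dy_1,\qquad\text{where }a=a_1(2^{n_1}y_1).
\end{equation}
When $k=1$, the set $\Gamma'$ is empty and all primed multipliers equal $1$.

\section{A multi-parameter L\'epingle inequality}\label{sec:4}

On $\RR^d$ let $\sE^i_t$ average in $x_i$ over dyadic intervals of length $2^{-t}$. For $t,z\in\ZZ^d$ put
\[
\sE_t:=\prod_i\sE^i_{t_i},\qquad\sD_z:=\prod_i(\sE^i_{z_i}-\sE^i_{z_i-1}).
\]

\begin{theorem}\label{thm:lep}
Let $p\in(1,\infty)$, and let $\mathcal E_t$ be either $\sE_t$ or $T[\eta_{t_1}\otimes\dots\otimes\eta_{t_d}]$. Then, uniformly over finite $Y\subset\ZZ^d$,
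\[
\big\|\big(\bS(\mathcal E_tf_\iota:t\in Y)\big)_\iota\big\|_{L^p(\ell^2)}\lesssim\|(f_\iota)_\iota\|_{L^p(\ell^2)}.
\]
\end{theorem}

By density we may work with Haar polynomials, that is, finite linear combinations of tensor products of Haar functions. For these the array $\sD f:=(\sD_zf)_z$ is finitely supported, and $\sE_tf=\sum_{z\preceq t}\sD_zf$. Iterating the Fefferman--Stein inequality and the Hilbert space valued Burkholder inequality gives the standard estimates
\begin{equation}\label{eq:LP}
\big\|(\sup_t\sE_t|f_\iota|)_\iota\big\|_{L^p(\ell^2)}\lesssim\|(f_\iota)_\iota\|_{L^p(\ell^2)}\simeq\|(\sD_zf_\iota)_{\iota,z}\|_{L^p(\ell^2)}.
\end{equation}

\subsection{Chains of boxes}
Fix $\rho\in(2,r)$. A \emph{box} is a set $(s,t]:=\ZZ^d\cap\prod_i(s_i,t_i]$ with $s\preceq t$ in $\ZZ^d$. Boxes $(s_j,t_j]$ form a \emph{chain} if $s_1\preceq t_1\preceq s_2\preceq t_2\preceq\dots$. For finitely supported $c:\ZZ^d\to\CC$ define norms recursively by $\Phi_0(c):=|c|$ and
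\[
\Psi_d(c):=\sup_{J}\Phi_{d-1}\Big(\sum_{z_d\in J}c(\cdot,z_d)\Big),\qquad
\Phi_d(c):=\sup_{(R_j)}\Big(\sum_j\Psi_d(c\ind{R_j})^\rho\Big)^{1/\rho}.
\]
Here $J$ runs over intervals and $(R_j)$ over chains of boxes. Intersecting a chain of boxes with a box $R$ gives a chain of boxes. Hence
\begin{equation}\label{eq:mono}
\Phi_d(c\ind R)\le\Phi_d(c),\qquad\Psi_d(c\ind R)\le\Psi_d(c).
\end{equation}

\begin{lemma}\label{lem:det}
One has $V^r(\sum_{z\preceq t}c(z):t\in\ZZ^d)\lesssim\max_\sigma\Phi_d(c\circ\sigma)$, where $\sigma$ runs over permutations of the coordinates.
\end{lemma}

\begin{proof}
\step1 Write $c(K)=\sum_{z\in K}c(z)$ and $j[l]=2^l\lfloor j/2^l\rfloor$. Given a chain $t_0\preceq\dots\preceq t_{2^L}$ and integers $0\le l_2\le\dots\le l_d<L$, put
\[
K_j:=(t_{j,1},t_{j+1,1}]\times\prod_{i=2}^d(t_{j[l_i+1],i},\,t_{j[l_i],i}],\qquad0\le j<2^L.
\]
We show by induction on $d$ that $\sum_j|c(K_j)|^\rho\le\Phi_d(c)^\rho$. This is clear for $d=1$.

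For $d\ge2$, group the indices $j$ according to $b=j[l_d+1]$. The $K_j$ of one group lie in $R_b:=(t_b,t_{b+2^{l_d+1}}]$. Their last side is either empty or equal to $J_b:=(t_{b,d},t_{b+2^{l_d},d}]$. Apply the inductive hypothesis to $\sum_{z_d\in J_b}(c\ind{R_b})(\cdot,z_d)$. It bounds the contribution of the group by $\Psi_d(c\ind{R_b})^\rho$. Since the $R_b$ form a chain, the assertion follows.

\step2 Select any $J$ of the increments along a given chain. Their endpoints can be included in a chain $t_0\preceq\dots\preceq t_{2^L}$, with $2^L\lesssim J$, such that each step changes at most one coordinate and each selected increment takes at most $d$ steps. We also arrange that $t_0$ lies strictly below the support of $c$ in every coordinate.

A step $j$ in the first coordinate has increment $c((t_{j,1},t_{j+1,1}]\times\prod_{i\ge2}(t_{0,i},t_{j,i}])$. The interval $(t_{0,i},t_{j,i}]$ is the disjoint union of the intervals $(t_{j[l+1],i},t_{j[l],i}]$ with $0\le l<L$. So the increment is a sum of $L^{d-1}$ terms, each of the form considered in Step 1 after a permutation of coordinates. Steps in the other coordinates are symmetric.

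The selected increments thus have $\ell^\rho$ norm $\lesssim(\log2J)^{d-1}\max_\sigma\Phi_d(c\circ\sigma)$. Hence the $J$-th largest increment is $\lesssim J^{-1/\rho}(\log2J)^{d-1}\max_\sigma\Phi_d(c\circ\sigma)$. This sequence is in $\ell^r$, because $r>\rho$.
\end{proof}

\subsection{The height function}
In the next proof, measuring increments against a running maximum is an idea taken from Zorin-Kranich \cite{ZK}.

\begin{lemma}\label{lem:height}
For Haar polynomials $f_\iota$ one has $\|(\Phi_d(\sD f_\iota))_\iota\|_{L^p(\ell^2)}\lesssim\|(f_\iota)_\iota\|_{L^p(\ell^2)}$.
\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial.

\step1 Let $\sD'$ denote the differences in the first $d-1$ variables. Since $\Phi_{d-1}$ is a norm, $\Psi_d(\sD f)\le2\sup_t\sE_t^d\,\Phi_{d-1}(\sD'f)$. The Fefferman--Stein inequality and the inductive hypothesis give
\begin{equation}\label{eq:Psi}
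\|(\Psi_d(\sD f_\iota))_\iota\|_{L^p(\ell^2)}\lesssim\|(f_\iota)_\iota\|_{L^p(\ell^2)}.
\end{equation}

\step2 Fix an array $c$ and write $\Psi=\Psi_d$. Put
\[
b(z):=\big\lceil\log_2\Psi(c\ind{\{w:\,w\preceq z\}})\big\rceil\in\ZZ\cup\{-\infty\}.
\]
By \eqref{eq:mono}, $b(z)$ is nondecreasing in $z$, and $\Psi(c\ind{(s,t]})\le2^{b(t)}\le2\Psi(c)$. For $b\in\ZZ$ and $m\in\NN$, call $(s,t]$ a \emph{$(b,m)$-box} if
\[
b(s)=b(t)=b\qquad\text{and}\qquad2^{b-m-1}<\Psi(c\ind{(s,t]})\le2^{b-m}.
\]
Let $N_{b,m}$ be the greatest length of a chain of $(b,m)$-boxes. It is finite, because the boxes of such a chain are disjoint and meet the support of $c$.

In any chain, the boxes with $b(s)<b(t)$ have distinct values of $b(t)$. They therefore contribute $O(\Psi(c)^\rho)$ to $\Phi_d(c)^\rho$. Every other box with a nonzero contribution is a $(b,m)$-box for some $b,m$. Hence
\begin{equation}\label{eq:count}
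\Phi_d(c)^\rho\lesssim\Psi(c)^\rho+\Psi(c)^{\rho-2}\sum_{m\ge0}2^{-m(\rho-2)}\sum_b4^{b-m}N_{b,m}.
\end{equation}

Let $h_{b,m}(z)$ be the greatest length of a chain of $(b,m)$-boxes whose upper corners are all $\preceq z$. This function is nondecreasing. With $\mathbf 1=(1,\dots,1)$, put
\[
U_{b,m,j}:=\big\{z:\ b(z-\mathbf 1)=b,\ \ h_{b,m}(z-\mathbf 1)\in\{j-1,j\}\big\}.
\]
Take a longest chain $R_j=(s_j,t_j]$, $j\in[N_{b,m}]$, of $(b,m)$-boxes. Clearly $h_{b,m}(s_j)\ge j-1$. Also $h_{b,m}(t_j)\le j$, since otherwise appending $R_{j+1},R_{j+2},\dots$ would produce a longer chain. Each $z\in R_j$ satisfies $s_j\preceq z-\mathbf 1\preceq t_j$, so $R_j\subseteq U_{b,m,j}$. By \eqref{eq:mono},
\[
4^{b-m}N_{b,m}\le4\sum_j\Psi(c\ind{U_{b,m,j}})^2.
\]
Inserting this into \eqref{eq:count} yields
\begin{equation}\label{eq:dom}
\Phi_d(c)\lesssim\Psi(c)+\sum_{m\ge0}2^{-m(\rho-2)/2}\Big(\sum_{b,j}\Psi(c\ind{U_{b,m,j}})^2\Big)^{1/2}.
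\end{equation}

\step3 Apply \eqref{eq:dom} to $c=\sD f(x)$. Whether $z\in U_{b,m,j}$ depends only on the values $\sD_wf(x)$ with $w\preceq z-\mathbf 1$. So $\ind{U_{b,m,j}}(z)$, as a function of $x$, is constant on the support of each Haar function of scale $z$. Therefore
\[
f^{b,m,j}:=\sum_z\ind{U_{b,m,j}}(z)\,\sD_zf
\]
is a Haar polynomial whose array is $c\ind{U_{b,m,j}}$. For fixed $m$ and $x$, each $z$ lies in at most two of the sets $U_{b,m,j}$. By \eqref{eq:Psi} and \eqref{eq:LP},
\[
\big\|(\Psi(\sD f_\iota^{b,m,j}))_{\iota,b,j}\big\|_{L^p(\ell^2)}\lesssim\big\|(\sD_zf_\iota^{b,m,j})_{\iota,b,j,z}\big\|_{L^p(\ell^2)}\lesssim\|(f_\iota)_\iota\|_{L^p(\ell^2)},
\]
uniformly in $m$. Summing over $m$ in \eqref{eq:dom} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lep}]
For $\sE_t$, the supremum is controlled by \eqref{eq:LP} and the variation by Lemmas \ref{lem:det} and \ref{lem:height}. For the oscillation we may replace the $I_j$ by their integer parts. Put $g_j=(\sE_{I_{j+1}}-\sE_{I_j})f$. If $I_j\preceq s\preceq t\preceq I_{j+1}$, then $(\sE_t-\sE_s)f=(\sE_t-\sE_s)g_j$. The $g_j$ involve disjoint sets of scales, so \eqref{eq:LP} applies again.

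For the smooth cutoffs, write $T[\eta_t]=\sE^i_{-t}+R^i_t$ in the variable $x_i$. The map $f\mapsto(R_t^if)_t$ is bounded from $L^p$ to $L^p(\ell^2)$; see \cite[Section 3]{JSW}, noting that a change of Schwartz kernel costs only a Littlewood--Paley square function. Being linear, this map extends to $\ell^2$-valued $f$.

Expand the product over $i$. In the term where $R^i$ occurs exactly for $i\in S$, partition $Y$ according to $(t_i)_{i\in S}$. Now apply (S1), (S3), the martingale case in the remaining variables, and the square function bound.
\end{proof}

\section{Exponential sum estimates}\label{sec:5}

For $\theta\in\mathbb Q^\Gamma$ let $q=q(\theta)$ be its least common denominator. Define
\[
G(\theta):=\EE_b\,\ex(\theta\cdot b^\Gamma),\qquad\mathfrak m_M(\zeta):=\int w_u(y)\,\ex\Big(\sum_\gamma2^{\gamma\cdot n}\zeta_\gamma y^\gamma\Big)dy.
\]
Here $b_i$ runs over $\ZZ/q\ZZ$ if $\bA_i=\ZZ_+$, and over its units if $\bA_i=\PP$. We have
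\begin{equation}\label{eq:decay}
|G(\theta)|\lesssim q(\theta)^{-c},\qquad|\mathfrak m_M(\zeta)|\lesssim\big(\max_\gamma M^\gamma|\zeta_\gamma|\big)^{-c}.
\end{equation}
The second bound is van der Corput's lemma \cite{CCW}. For complete sums the first is classical \cite[Chapter 2]{ACK}, with some exponent $\delta\le1/D$. For sums over units, M\"obius inversion bounds $|G(\theta)|$ by $(q/\varphi(q))^k$ times a sum over $h_1,\dots,h_k\mid q$. Each term is $(h_1\cdots h_k)^{-1}$ times the modulus of a normalized complete sum with coefficients $\theta_\gamma h^\gamma$. These have common denominator at least $q(h_1\cdots h_k)^{-D}$. So each term is $O(q^{-\delta})$, and the divisor bound gives \eqref{eq:decay}.

\begin{lemma}\label{lem:SW}
Let $A\ge1$ and $n_*\ge1$. If $q(\theta)\le n_*^A$ and $|\zeta_\gamma|\le n_*^AM^{-\gamma}$ for all $\gamma$, then
\[
m_M(\theta+\zeta)=G(\theta)\mathfrak m_M(\zeta)+O(n_*^{-A}).
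\]
\end{lemma}

\begin{proof}
Let $A'$ be arbitrary and $0<y\le M_i$. By the Siegel--Walfisz theorem, or trivially if $\bA_i=\ZZ_+$, two approximations hold with error $O_{A'}(M_in_*^{-A'})$. First, $a_i(y)$ equals $y$. Second, the measure of $\{z\le y:a_i(z)\equiv b\bmod q\}$ equals $y$ times the probability given to $b$ in the definition of $G$.

Cut each $(0,M_i]$ into $\lceil n_*^{2A}\rceil$ equal intervals, and take $A'$ large. On each product of these intervals, $\ex(\zeta\cdot\mathbf a(y)^\Gamma)$ and $\ex(\zeta\cdot y^\Gamma)$ are within $O(n_*^{-A})$ of the same constant. The mean of $\ex(\theta\cdot\mathbf a(y)^\Gamma)$ there is $G(\theta)+O(n_*^{-A})$. Summing over the products proves the lemma.
\end{proof}

We quote two facts about real polynomials $g(m)=\sum_{j=0}^D\alpha_jm^j$.
\begin{itemize}
\item[(W)] Let $\Lambda$ be the constant $1$ or the von Mangoldt function. For each $A$ there is $A'$ with the following property. If $N$ is a large integer and $|\sum_{N<m\le2N}\Lambda(m)\ex(g(m))|\ge N(\log N)^{-A}$, then some positive integer $q\le(\log N)^{A'}$ satisfies $\|q\alpha_j\|\le(\log N)^{A'}N^{-j}$ for all $j\in[D]$.
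\item[(R)] Let $0<\delta<1/2$, $\varepsilon\le\delta/4$ and $N\ge\delta^{-C}$. If $\|g(m)\|\le\varepsilon$ for at least $\delta N$ values $m\in[N]$, then some positive integer $q\lesssim\delta^{-C}$ satisfies $\|q\alpha_j\|\lesssim\varepsilon\delta^{-C}N^{-j}$ for $0\le j\le D$.
\end{itemize}
For (W) see \cite[Lemma 3.1, and Theorem 1.3 with $H=N$]{MS}; expanding $g$ about $N$, as is done there, makes no difference. Statement (R) is \cite[Lemma 4.5]{GT} for $j\ge1$. The case $j=0$ follows by evaluating at one of the given $m$.

From now on $Q$ is a power of two. For $B\ge1$ put $Y_Q:=\{M\in[2,\infty)^k:n_*^B\ge Q\}$. Define
\begin{equation}\label{eq:L}
\begin{split}
L_M^Q(\xi)&:=\sum_{\theta\in\cR_Q^\Gamma}G(\theta)\,\mathfrak m_M(\xi-\theta)\prod_{\gamma\in\Gamma}\eta\big(2^{\gamma\cdot n}(\xi_\gamma-\theta_\gamma)/Q\big)\\
&\phantom:=\sum_{\theta\in\cR_Q^\Gamma}G(\theta)\int w_u(y)\prod_{\gamma\in\Gamma}\phi_{y^\gamma}\big(2^{\gamma\cdot n}(\xi_\gamma-\theta_\gamma)\big)\,dy,
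\end{split}
\end{equation}
where $\phi_v(\zeta):=\ex(v\zeta)\eta(\zeta/Q)$. The phrase ``$Q$ is large'' allows dependence on $B$ and $p$. For large $Q$ and $M\in Y_Q$, the summands have disjoint supports.

\begin{proposition}\label{prop:single}
For large $Q$ and $M\in Y_Q$ one has $\sup_\xi|m_M(\xi)-L_M^Q(\xi)|\lesssim Q^{-c}$.
\end{proposition}

\begin{proof}
We induct on $k$, and may assume that $\ell:=n_*=n_1$. In this proof, exponents $O(1)$ may depend on $B$.

\step1 We show that if $|m_M(\xi)|\ge\ell^{-B}$, then
\begin{equation}\label{eq:major}
\text{there is $q\le\ell^{O(1)}$ with }\|q\xi_\gamma\|\le\ell^{O(1)}M^{-\gamma}\text{ for all }\gamma\in\Gamma.
\end{equation}
If $k=1$, then $Mm_M(\xi)$ is, up to $O(M^{2/3})$, a sum of $O(\ell)$ sums of the kind in (W). One of them is $\gtrsim M\ell^{-B-1}$. This forces $N\gtrsim M\ell^{-B-1}$, and (W) gives \eqref{eq:major}.

Let $k\ge2$. By \eqref{eq:freeze}, we have $|m'_{M'}(\tau_a\xi)|\ge\ell^{-B}/2$ for $\gtrsim\ell^{-B-1}M_1$ integers $a\in[2M_1]$. Apply the proposition in $k-1$ variables, with $Q'\simeq\ell^{(B+1)/c}$ and a correspondingly larger exponent in place of $B$. It shows that $\tau_a\xi$ lies in the support of $L'^{Q'}_{M'}$. Thus for each such $a$ and each $\beta\in\Gamma'$ there is $q\le Q'$ with
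\[
\|q(\tau_a\xi)_\beta\|\lesssim Q'^2(M')^{-\beta}\le Q'^22^{-\ell}.
\]
For each $\beta$, pigeonhole $q$ and apply (R) to $a\mapsto q(\tau_a\xi)_\beta$. Multiplying the resulting denominators gives \eqref{eq:major} for all $\gamma=(j,\beta)$ with $\beta\ne0$.

Next, fix integer values $b_i\le2M_i$ of the variables $2,\dots,k$ for which the average in the first variable has modulus at least $\ell^{-B}$. The case $k=1$ gives $q'\le\ell^{O(1)}$ with
\[
\Big\|q'\Big(\xi_{j,0}+\sum_{\beta\in\Gamma'}\xi_{j,\beta}b^\beta\Big)\Big\|\le\ell^{O(1)}M_1^{-j},\qquad j\in[D].
\]
Together with the bounds already found, this gives \eqref{eq:major} for $\beta=0$.

\step2 Enlarge the exponents so that \eqref{eq:major} also holds on the support of $L_M^Q$. Where \eqref{eq:major} fails, $|m_M-L_M^Q|\le\ell^{-B}\le Q^{-1}$.

Where it holds, write $\xi=\theta+\zeta$ accordingly. Lemma \ref{lem:SW} gives $m_M(\xi)=G(\theta)\mathfrak m_M(\zeta)+O(Q^{-1})$, and no fraction other than $\theta$ contributes to \eqref{eq:L}. Hence $L_M^Q(\xi)=G(\theta)\mathfrak m_M(\zeta)$, unless $q(\theta)>Q$ or $\max_\gamma M^\gamma|\zeta_\gamma|>Q$. In those cases both quantities are $O(Q^{-c})$ by \eqref{eq:decay}.
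\end{proof}

\section{Multi-parameter Ionescu--Wainger theory for chain norms}\label{sec:6}

\subsection{Projections}
For $\Delta\subseteq\Gamma$ put $\Pi_n^{H,\Delta}(\xi):=\prod_{\gamma\in\Delta}\Theta_H[\eta_{\gamma\cdot n}](\xi_\gamma)$. The next proof uses the familiar division into small and large scales, as in \cite[Section 6]{BMSW}, in each coordinate separately.

\begin{proposition}\label{prop:proj}
Let $Y$ be finite, with $2^{\gamma\cdot n}\ge2H^{2p_0}$ for all $M\in Y$ and $\gamma\in\Delta$. Then
\[
\big\|\big(\bS(T[\Pi_n^{H,\Delta}]f_\iota:M\in Y)\big)_\iota\big\|_{\ell^p(\ell^2)}\lesssim(\kappa_p(H)\log H)^{|\Delta|}\|(f_\iota)_\iota\|_{\ell^p(\ell^2)}.
\]
\end{proposition}

\begin{proof}
Write $\pi_t=\Theta_H[\eta_t]$, and let $t_0$ be the least integer with $2^{t_0}\ge2H^{2p_0}$. By (S3) it suffices to treat $\prod_{\gamma\in\Delta}\pi_{t_0+t_\gamma}(\xi_\gamma)$ for $t$ in a finite subset of $\NN^\Delta$. Put $q=H!$, and choose $N=2^L$ with $2^N\ge16q$ and $L\lesssim\log H$. By (S1) we may fix which coordinates are \emph{small}, meaning $t_\gamma<N$, and which are \emph{large}.

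In a large coordinate we use the identity
\[
\pi_{t_0+t}(\xi)=\pi_{t_0+N-1}(\xi)\sum_{b\in\ZZ}\eta_{t_0+t}(\xi-b/q).
\]
In a small coordinate, with $t[l]=2^l\lfloor t/2^l\rfloor$, we use
\[
\pi_{t_0+t}=\pi_{t_0}+\sum_{l<L}(\pi_{t_0+t[l]}-\pi_{t_0+t[l+1]}).
\]
At the cost of a factor $(L+1)^{|\Delta|}$, keep just one of these terms in each small coordinate. Call its level $l_\gamma$, with $l_\gamma=L$ for the term $\pi_{t_0}$.

Partition the index set according to $\alpha=(t_\gamma[l_\gamma])_{\gamma\text{ small}}$. On each cell, only the sums over $b$ depend on $t$. They act on the function $g_{\iota,\alpha}$ obtained by applying all the other factors to $f_\iota$. By (S1), (S3), the sampling principle and Theorem \ref{thm:lep}, the resulting norm is $\lesssim\|(g_{\iota,\alpha})_{\iota,\alpha}\|_{\ell^p(\ell^2)}$.

At a fixed level, the nonzero differences are taken across disjoint intervals of scales. The corresponding signed sums of the $\eta_s-\eta_{s'}$ are therefore Mikhlin multipliers with uniform bounds. Now \eqref{eq:IW} completes the proof.
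\end{proof}

\subsection{Regular families}
Let $S\subseteq[k]$ and $\Delta:=\{\gamma\in\Gamma:\gamma_i>0\text{ for some }i\in S\}$. Write $\xi^0:=(\xi_\gamma)_{\gamma\notin\Delta}$. Let $Y$ be a nonempty union of dyadic boxes $\prod_i[2^{n_i},2^{n_i+1})$, on which $n_i$ is constant for $i\notin S$ and $2^{n_i}\ge H^6$ for $i\in S$. We call $(\mathfrak a_M:M\in Y)$ \emph{$(S,H)$-regular} if
\[
\mathfrak a_M(\xi)=\sum_{\theta\in\cR_H^\Delta}\int w_u(y)\,F\Big(y,\xi^0,\theta,\big(2^{\gamma\cdot n}(\xi_\gamma-\theta_\gamma)\big)_{\gamma\in\Delta}\Big)dy,
\]
where $F(y,\xi^0,\theta,\zeta)$ is independent of $M$, is $1$-periodic in $\xi^0$ and $\theta$, and has the following properties for $y\in(0,2)^k$.
\begin{itemize}
\item[(a)] $F$ is $O(1)$, is $O(1)$-Lipschitz in $\zeta$, and vanishes when $|\zeta|_\infty>2H$.
\item[(b)] If $i\in S$ and $\zeta_\gamma=0$ for all $\gamma$ with $\gamma_i>0$, then $F$ does not depend on $y_i$.
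\end{itemize}
For example, the second line of \eqref{eq:L} shows that $L^Q$ is $(S,H)$-regular whenever $Q$ is large, $Q\le H$ and $Y\subseteq Y_Q$.

\begin{lemma}\label{lem:reg}
If $\mathfrak a$ is $(S,H)$-regular and $|\mathfrak a_M(\xi)|\le\delta$ for all $M\in Y$ and all $\xi$, then
\[
\|\mathfrak a\|_{2,Y}\lesssim\delta^{1/4}(\log H)^{|\Gamma|}.
\]
\end{lemma}

\begin{proof}
The points of $\cR_H$ are $H^{-2}$-separated. So only the $\theta=\theta(\xi)$ nearest to $\xi$ can contribute, and $|\int w_uF\,dy|\le\delta$ for all values of the other arguments.

\step1 We decompose $F$ in the manner of Ricci and Stein \cite{RS}. Let $Z_\gamma$ be the operation of setting $\zeta_\gamma=0$. Then
\[
F=\sum_{E\subseteq\Delta}F^E\prod_{\gamma\in\Delta\setminus E}\eta(\zeta_\gamma),\qquad F^E:=\prod_{\gamma\in E}\big(1-\eta(\zeta_\gamma)Z_\gamma\big)\prod_{\gamma\in\Delta\setminus E}Z_\gamma\,F.
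\]
The function $F^E$ involves $\zeta_\gamma$ only for $\gamma\in E$, and $|\int w_uF^E\,dy|\lesssim\delta$. By (a) it is $O(|\zeta_\gamma|)$ for each $\gamma\in E$. Hence
\[
|F^E|\lesssim\omega(\zeta):=\prod_{\gamma\in E}\min(1,|\zeta_\gamma|)^{1/|\Gamma|}\,\ind{|\zeta_\gamma|\le2H}.
\]
By (b), $F^E$ does not depend on $y_i$ for $i\in S\setminus\langle E\rangle$.

\step2 For $v\in[1,2)$ and $l\in\NN$ let $v^{(l)}=2^{-l}\lfloor2^lv\rfloor$, and interpret $w_{v^{(-1)}}$ as $0$. For $j\in\NN^k$ put
\[
w_{u,j}:=\bigotimes_i\big(w_{u_i^{(j_i)}}-w_{u_i^{(j_i-1)}}\big),\qquad|j|:=\sum_ij_i.
\]
Then $w_u=\sum_jw_{u,j}$ and $\|w_{u,j}\|_{L^1}\lesssim2^{-|j|}$. Each $w_{u,j}$ is a signed sum of at most $2^k$ functions $w_{\tilde u}$. We obtain
\[
\mathfrak a_M=\sum_{E,j}\Pi_n^{H,\Delta\setminus E}\,\mathfrak c_\alpha^{E,j},\qquad
\mathfrak c_\alpha^{E,j}(\xi):=\int w_{u,j}(y)F^E(y,\xi^0,\theta(\xi),\zeta)\,dy,
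\]
where $\zeta_\gamma=2^{\gamma\cdot n}(\xi_\gamma-\theta_\gamma(\xi))$. The last multiplier depends on $M$ only through
\[
\alpha:=\big((\gamma\cdot n)_{\gamma\in E},\,(u_i^{(j_i)})_{i\in[k]}\big).
\]
It vanishes unless $j_i=0$ for all $i\in S\setminus\langle E\rangle$, because the factors of $w_{u,j}$ with $j_i\ge1$ have mean zero. For the remaining $j$, the fibres of $\alpha$ are convex in $Y$. This follows from \eqref{eq:fibre}, the constancy of $n_i$ for $i\notin S$, and the fact that $u_i^{(0)}=1$.

By (S1), Proposition \ref{prop:proj} and Plancherel's theorem, the $(E,j)$ term has norm
\[
\lesssim(\log H)^{|\Delta\setminus E|}\sup_\xi\Big(\sum_\alpha|\mathfrak c_\alpha^{E,j}(\xi)|^2\Big)^{1/2}.
\]
Now $|\mathfrak c_\alpha^{E,j}|\lesssim\min(\delta,2^{-|j|}\omega(\zeta))$, so $|\mathfrak c_\alpha^{E,j}|^2\lesssim\delta^{1/2}2^{-3|j|/2}\omega(\zeta)$. The second component of $\alpha$ takes $2^{|j|}$ values. The sum of $\omega(\zeta)$ over the first component is $O((\log H)^{|E|})$. The $(E,j)$ term is thus $O(\delta^{1/4}2^{-|j|/4}(\log H)^{|\Gamma|})$, which is summable in $j$.
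\end{proof}

\subsection{The main terms}

\begin{proposition}\label{prop:L}
For $p\in(1,\infty)$ and large $Q$,
\[
\|L^{2Q}-L^Q\|_{p,Y_{2Q}}\lesssim Q^{-c_p},\qquad\|L^Q\|_{p,Y_Q}\lesssim1.
\]
\end{proposition}

\begin{proof}
The family $L^{2Q}-L^Q$ is $([k],2Q)$-regular, and it is uniformly $O(Q^{-c})$ by Proposition \ref{prop:single}. Lemma \ref{lem:reg} gives the first bound for $p=2$. It now suffices to show that
\begin{equation}\label{eq:crude}
\|L^Q\|_{p,Y_Q}\lesssim_\varepsilon Q^\varepsilon\qquad\text{for all }p\in(1,\infty)\text{ and }\varepsilon>0.
\end{equation}
Indeed, interpolation then gives the first bound for all $p$, and telescoping gives the second.

Put $\nu=\lfloor Q^{1/B}/2\rfloor$. For $M\in Y_Q$ we have $L_M^Q=\mathcal G\,\mathcal U_M$, where
\[
\mathcal G(\xi):=\sum_{\theta\in\cR_Q^\Gamma}G(\theta)\prod_\gamma\eta_\nu(\xi_\gamma-\theta_\gamma),\qquad
\mathcal U_M(\xi):=\int w_u(y)\prod_\gamma\Theta_Q[\phi_{y^\gamma}(2^{\gamma\cdot n}\,\cdot)](\xi_\gamma)\,dy.
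\]

\step1 We compare $\mathcal G$ with an average, as in \cite[Section 7]{BMSW}. Let $N\in\RR^k$ have all coordinates equal to $2^{\nu/(2kD)}$. By \eqref{eq:IW}, the multiplier $m_N(\xi)\prod_\gamma\Theta_Q[\eta_\nu](\xi_\gamma)$ has $\ell^p$ operator norm $O_\varepsilon(Q^\varepsilon)$.

Its difference from $\mathcal G$ is a sum over at most $Q^{2|\Gamma|}$ fractions $\theta$ modulo $1$. The kernel $K$ of $\bigotimes_\gamma\eta_\nu$ satisfies $\|K\|_{\ell^1}\lesssim1$ and $\|K(\cdot-v)-K\|_{\ell^1}\lesssim2^{-\nu}|v|$. The operator $T[m_N]$ is an average of translations by vectors $v=O(2^{\nu/2})$. So the kernel of each summand has $\ell^1$ norm
\[
\lesssim|m_N(\theta)-G(\theta)|+2^{-\nu/2}\lesssim Q^{-2|\Gamma|},
\]
by Lemma \ref{lem:SW} with $A=3B|\Gamma|$. Hence $T[\mathcal G]$ has norm $O_\varepsilon(Q^\varepsilon)$ on $\ell^p$.

\step2 Write $\phi_v=\eta+\psi_v$, where $v=O(1)$. Then $|\psi_v(\zeta)|\lesssim\min(1,|\zeta|)\ind{|\zeta|\le2Q}$. The kernel $K_v$ of $\psi_v$ satisfies $\int(1+|x|)|K_v|\lesssim1$ and $\int|K_v'|\lesssim Q$. So every finite sum $\sum_t\pm\psi_v(2^t\,\cdot)$ is bounded by $O(\log Q)$, and its kernel has H\"ormander constant
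\[
\lesssim\sup_{h>0}\sum_{t\in\ZZ}\min\big(1,\,Qh2^{-t},\,2^t/h\big)\lesssim\log Q.
\]
By Calder\'on--Zygmund theory, \eqref{eq:IW} holds for the family $(\psi_v(2^t\,\cdot))_{t\ge Q^{1/B}}$, with $H=Q$ and $K\lesssim\log Q$.

Expand the product defining $\mathcal U_M$, and consider the term in which $\psi$ occurs exactly for $\gamma\in E$. After integrating out the $y_i$ with $i\notin\langle E\rangle$, it equals
\[
\int_{(0,2)^{\langle E\rangle}}\Big(\prod_{i\in\langle E\rangle}w_{u_i}(y_i)\Big)\,\Pi_n^{Q,\Gamma\setminus E}(\xi)\prod_{\gamma\in E}\Theta_Q[\psi_{y^\gamma}(2^{\gamma\cdot n}\,\cdot)](\xi_\gamma)\,dy.
\]
Fix $y$ and partition according to $(\gamma\cdot n)_{\gamma\in E}$. On each cell the first factor is removed by \eqref{eq:fibre} and (S2). Then (S1), Proposition \ref{prop:proj} and \eqref{eq:IW} give $\|\mathcal U\|_{p,Y_Q}\lesssim(\kappa_p(Q)\log Q)^{|\Gamma|}$. This proves \eqref{eq:crude}.
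\end{proof}

\section{Multi-parameter circle method: Proof of Theorem \ref{thm:Z}}\label{sec:7}

We prove Theorem \ref{thm:Z} by induction on $k$, together with the following approximation theorem.

\begin{theorem}\label{thm:approx}
There is $c>0$ such that, for every $B\ge1$ and all large $Q$, one has $\|m-L^Q\|_{2,Y_Q}\lesssim Q^{-c}$.
\end{theorem}

Assume both theorems for $k-1$ variables. When $k=1$ this assumption holds trivially.

\subsection{Freezing the shortest variable}
For integers $\ell\ge-1$ let $Z_\ell:=\{M:n_1=n_*=\ell\}$. Suppose that on $Z_\ell$ we have
\[
\mathfrak c_M(\xi)=\int w_{u_1}(y_1)\,\ex(\tau_a^0\xi)\,\mathfrak c_{a,M}(\xi)\,dy_1,\qquad a=a_1(2^\ell y_1).
\]
The factor $\ex(\tau_a^0\xi)$ is a translation. So (S2) and Minkowski's inequality give, for finite $Y\subset Z_\ell$,
\begin{equation}\label{eq:mink}
\|\bS(T[\mathfrak c_M]f:M\in Y)\|_{\ell^p}\lesssim\int_0^2\|\bS(T[\mathfrak c_{a,M}]f:M\in Y)\|_{\ell^p}\,dy_1.
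\end{equation}
The map $\tau_a$ is an automorphism of $\TT^\Gamma$ followed by a coordinate projection. By this and (S3), composing a $(k-1)$-parameter family with $\tau_a$ does not increase its norm. Thus \eqref{eq:freeze} and the inductive hypothesis yield
\begin{equation}\label{eq:slabp}
\|m\|_{p,Z_\ell}\lesssim1\qquad\text{for all $p\in(1,\infty)$, uniformly in }\ell.
\end{equation}

\subsection{The error term}
Let $Q_\ell$ be the largest power of two not exceeding $\ell^B$.

\begin{claim}\label{claim}
For large $\ell$ one has $\|m-L^{Q_\ell}\|_{2,Z_\ell}\lesssim\ell^{C-cB}$.
\end{claim}

\begin{proof}
Write $Q=Q_\ell$. We may assume that $2Q\le2^\ell$, and that $a_1(2^\ell y_1)\le2^{\ell+2}$ for $y_1\le2$.

\step1 Define $\mathfrak b_M$ by replacing $m'_{M'}$ with $L'^Q_{M'}$ in \eqref{eq:freeze}. By \eqref{eq:mink} and Theorem \ref{thm:approx} for $k-1$ variables,
\[
\|m-\mathfrak b\|_{2,Z_\ell}\lesssim Q^{-c}.
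\]
It remains to bound $\mathfrak b-L^Q$. All these multipliers are continuous, so Proposition \ref{prop:single} gives
\begin{equation}\label{eq:small}
|\mathfrak b_M(\xi)-L_M^Q(\xi)|\lesssim Q^{-c}\qquad\text{for all }M\in Z_\ell\text{ and all }\xi.
\end{equation}

\step2 There is $C_0=C_0(D)\in\ZZ_+$ such that $H:=2^{C_0\ell}$ has the following property. If
\[
\dist((\tau_a\xi)_\beta,\cR_Q)\le2Q2^{-t}
\]
for $D+1$ distinct integers $a\in[2^{\ell+2}]$, then
\begin{equation}\label{eq:vander}
\dist(\xi_{j,\beta},\cR_H)\le H2^{-j\ell-t}\qquad\text{for }0\le j\le D.
\end{equation}
This is Cramer's rule. The Vandermonde determinant is nonzero, it and its cofactors are integers of size $2^{O_D(\ell)}$, and $Q\le2^\ell$.

Partition $Z_\ell$ according to the set $S=\{i:2^{n_i}\ge H^{D+6}\}$ and the values $(n_i)_{i\notin S}$. There are $O(\ell^{k-1})$ cells, and each is a product of intervals. By (S1) it suffices to treat one cell $Y$. Since $1\notin S$, the set $\Delta$ attached to $S$ in Section \ref{sec:6} has the form $\{0,\dots,D\}\times\Delta'$ with $\Delta'\subseteq\Gamma'$. Put
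\[
\chi_M(\xi):=\prod_{\gamma\in\Delta}\Theta_H[\eta(2^{\gamma\cdot n}\cdot/H)](\xi_\gamma).
\]
Then $0\le\chi_M\le1$ and $L_M^Q\chi_M=L_M^Q$. Hence
\begin{equation}\label{eq:split}
\mathfrak b-L^Q=(\mathfrak b-L^Q)\chi+\mathfrak b(1-\chi).
\end{equation}

\step3 We show that $(L'^Q\circ\tau_a)\chi$ is $(S,H)$-regular for each $a\in[2^{\ell+2}]$. On the support of $\chi_M$ write $\xi_\gamma=\theta_\gamma+2^{-\gamma\cdot n}\zeta_\gamma$ for $\gamma\in\Delta$, with $\theta\in\cR_H^\Delta$ and $|\zeta|_\infty\le2H$. For $\beta\in\Delta'$,
\[
(\tau_a\xi)_\beta=(\tau_a\theta)_\beta+2^{-\beta\cdot n'}\tilde\zeta_\beta,\qquad\tilde\zeta_\beta:=\sum_{j=0}^D(2^{-\ell}a)^j\zeta_{j,\beta}=O(H).
\]
The rational $(\tau_a\theta)_\beta$ has denominator at most $H^{D+1}$. Its distance from any other point of $\cR_Q$ is therefore at least $H^{-D-2}$, whereas $2^{-\beta\cdot n'}\le H^{-D-6}$. So a fraction $\theta'\in\cR_Q^{\Gamma'}$ contributes to $L'^Q_{M'}(\tau_a\xi)$ only if $\theta'_\beta=(\tau_a\theta)_\beta$ for all $\beta\in\Delta'$. Summing over such $\theta'$, we obtain the required representation with
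\[
F_a:=\prod_{\gamma\in\Delta}\eta(\zeta_\gamma/H)\prod_{\beta\in\Delta'}\phi_{(y')^\beta}(\tilde\zeta_\beta)\sum_{\theta'}G'(\theta')\prod_{\beta\in\Gamma'\setminus\Delta'}\phi_{(y')^\beta}\big(2^{\beta\cdot n'}((\tau_a\xi)_\beta-\theta'_\beta)\big).
\]
The sum has at most one nonzero term. It involves only $\theta$, $\xi^0$, and the $y_i$ and the fixed $n_i$ with $i\notin S$. Property (a) holds because $2^{-\ell}a\le4$, and (b) holds because $\phi_v(0)=1$.

It follows that $\mathfrak b\chi$ is regular too, with $F=\ex(\tau_a^0\xi)F_a$ and $a=a_1(2^\ell y_1)$. Hence so is $(\mathfrak b-L^Q)\chi=\mathfrak b\chi-L^Q$. Lemma \ref{lem:reg} and \eqref{eq:small} give
\[
\|(\mathfrak b-L^Q)\chi\|_{2,Y}\lesssim\ell^{|\Gamma|}Q^{-c/4}.
\]
Put $\mathfrak c_{a,M}:=(L'^Q_{M'}\circ\tau_a)(1-\chi_M)$. Lemma \ref{lem:reg} with $\delta\simeq1$, and Proposition \ref{prop:L} in $k-1$ variables, also give
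\begin{equation}\label{eq:ca}
\|\mathfrak c_a\|_{2,Y}\lesssim\ell^{|\Gamma|}.
\end{equation}

\step4 For the last term in \eqref{eq:split} we use the fact that the major arcs belonging to different values of $a$ hardly overlap. This should be compared with the major arcs rigidity of \cite{H}. Let
\[
\Omega_a:=\bigcup_{M\in Y}\{\xi:\mathfrak c_{a,M}(\xi)\ne0\}.
\]
If $\xi\in\Omega_a$, then there are $\beta\in\Delta'$ and $t=\beta\cdot n'$ such that $\dist((\tau_a\xi)_\beta,\cR_Q)\le2Q2^{-t}$ while \eqref{eq:vander} fails. The same $\beta$ cannot serve $D+1$ values of $a$, since Step 2 would then apply with the smallest of the corresponding $t$. So each $\xi$ belongs to at most $D|\Gamma'|$ of the sets $\Omega_a$.

Let $f_a:=T[\ind{\Omega_a}]f$. Then $T[\mathfrak c_{a,M}]f=T[\mathfrak c_{a,M}]f_a$ and $\sum_a\|f_a\|_{\ell^2}^2\lesssim\|f\|_{\ell^2}^2$. Each value of $a=a_1(2^\ell y_1)$ is taken on a set of $y_1$ of measure $O(\ell2^{-\ell})$. By \eqref{eq:mink}, \eqref{eq:ca} and the Cauchy--Schwarz inequality,
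\[
\|\mathfrak b(1-\chi)\|_{2,Y}\lesssim\ell^{|\Gamma|}(\ell2^{-\ell})^{1/2}.
\]
Since $Q\simeq\ell^B$, the claim follows.
\end{proof}

\subsection{Completion of the induction}
For $M\in Y_Q$, with $Q'$ running over powers of two, we have
\begin{equation}\label{eq:final}
m_M-L_M^Q=\big(m_M-L_M^{Q_{n_*}}\big)+\sum_{Q'\ge Q}\ind{Y_{2Q'}}(M)\big(L_M^{2Q'}-L_M^{Q'}\big).
\end{equation}
Each $Y_{2Q'}$ is convex, and so is its complement. By (S1) and Proposition \ref{prop:L}, the sum over $Q'$ has $\|\cdot\|_{p,Y_Q}$ norm $O(Q^{-c_p})$.

To treat the first term, partition according to $\ell=n_*$ and the least $i$ with $n_i=\ell$. The cells are convex, and each lies in $Z_\ell$ after a permutation of the variables.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $c,C$ be as in Claim \ref{claim}. The set $Y_Q$ grows with $B$, so we may assume that $cB\ge2C+2$. The first term in \eqref{eq:final} then has norm
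\[
\lesssim\sum_{\ell\ge Q^{1/B}}\ell^{-1-cB/2}\lesssim Q^{-c/2}.
\]
This proves the theorem with the exponent $\min(c/2,c_2)$, which does not depend on $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Choose $p_1\in(1,\infty)$ and $\sigma\in(0,1]$ with $1/p=\sigma/2+(1-\sigma)/p_1$. By \eqref{eq:slabp} and Proposition \ref{prop:L}, we have $\|m-L^{Q_\ell}\|_{p_1,Z_\ell}\lesssim1$ for large $\ell$. Interpolation with Claim \ref{claim} gives
\[
\|m-L^{Q_\ell}\|_{p,Z_\ell}\lesssim\ell^{\sigma(C-cB)}\le\ell^{-2},
\]
once $B$ is chosen large enough in terms of $p$.

Now fix one large $Q$. By \eqref{eq:final} and Proposition \ref{prop:L}, $\|m\|_{p,Y_Q}\lesssim1$. The complement of $Y_Q$ in $[1/2,\infty)^k$ consists of finitely many of the cells above, and \eqref{eq:slabp} applies to each. This completes the induction, and with it the proof of Theorem \ref{thm:main}.
\end{proof}

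\end{document}
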